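\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, enumerate}

\newcommand{\F}{{\mathbb{F}}}
\newcommand{\Hy}{{\mathbb{H}}}
\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\Sp}{{\mathrm{Sp}}}
\newcommand{\Ort}{{\mathrm{O}}}
\newcommand{\sg}{{\mathrm{sg}}}
\newcommand{\cS}{{\mathcal{S}}}
\newcommand{\cR}{{\mathcal{R}}}

\numberwithin{equation}{section}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Rem}[equation]{Remark}

\title[Theta lifts of unitary representations]{Theta lifts of unitary representations for dual pairs $(\mathrm{Sp}(W),\mathrm{O}(V))$: the optimal range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E50; Secondary 22D10, 11F27}

\begin{document}

\begin{abstract}
We determine the dimensions in which the theta lift from a $p$-adic symplectic group $\Sp(W)$ to the even orthogonal groups $\Ort(V)$ preserves unitarity: this happens if and only if $2\dim V\geq 3\dim W$. This is the optimal form of Li's theorem on the stable range, which requires $\dim V\geq 2\dim W$. For the lifts in the opposite direction we obtain the same ratio, and locate the threshold up to two steps in the Witt tower.
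\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be a nonarchimedean local field of characteristic $0$. Let $W$ be a symplectic space of dimension $n$ over $\F$, and $V$ a quadratic space of even dimension $m$. By Howe duality \cite{Wa,GT}, an irreducible representation $\pi$ of $\Sp(W)$ has a theta lift $\theta(\pi,V)$, which is zero or an irreducible representation of $\Ort(V)$. The occurrence and the Langlands data of this lift were found by Atobe and Gan \cite{AG} for tempered $\pi$, by Baki\'c \cite{Ba} for generic $\pi$, and by Baki\'c and Hanzer \cite{BH1} in general.

These results do not say whether the lift of a unitary representation is unitary. The basic theorem on this question is due to Li \cite{Li1}: the answer is positive in the stable range, where $V$ has Witt index at least $n$, so that $m\geq 2n$. It is the source of the unitary representations constructed in \cite[\S8]{Ba}, and the main tool of the recent work \cite{CZ2} on the unitary dual. The results known to us outside the stable range put a condition on $\pi$. It is assumed to be tempered \cite{HLS}, or to have matrix coefficients of restricted growth (\cite{He,BMSZ}, over $\mathbb{R}$), or to lie in an Arthur packet for which the Adams conjecture holds \cite{Mo,BH2,Ha}. See \cite{Se} for a survey.

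Our main result gives the exact range of dimensions in which no condition on $\pi$ is needed. We write $\Hy$ for the hyperbolic plane.

\begin{Thm}\label{thm:main}
Let $n$ and $m$ be positive even integers, and $W$ a symplectic space of dimension $n$.
\begin{enumerate}[(i)]
\item If $2m\geq 3n$, then $\theta(\pi,V)$ is zero or unitary for every quadratic space $V$ of dimension $m$ and every irreducible unitary representation $\pi$ of $\Sp(W)$.
\item If $2m<3n$, there are such $V$ and $\pi$ for which $\theta(\pi,V)$ is non-zero and not unitary. When $m>n$ one can take any $V$ of the form $V'\oplus\Hy^{n/2}$, with $\pi$ the lift to $\Sp(W)$ of the determinant character of $\Ort(V')$.
\end{enumerate}
\end{Thm}

In the other direction the threshold depends on the Witt index $r$, which lies between $n/2-2$ and $n/2$.

\begin{Thm}\label{thm:orth}
Let $W$ be a quadratic space of even dimension $n$ and Witt index $r$, and $V$ a symplectic space of dimension $m\geq n$.
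\begin{enumerate}[(i)]
\item If $m\geq 2n-r$, every irreducible unitary representation of $\Ort(W)$ has a zero or unitary lift to $\Sp(V)$.
\item If $m\leq 2n-r-5$, some irreducible unitary representation of $\Ort(W)$ has a non-zero lift to $\Sp(V)$ which is not unitary.
\end{enumerate}
\end{Thm}

Theorem \ref{thm:orth} leaves two values of $m$ undecided, and we do not settle them. Both theorems hold in every residual characteristic. The proofs are local and do not use Arthur's classification.

The paper is organized as follows. Sections \ref{sec:prelim} and \ref{sec:theta} collect the notation and the facts on theta correspondence that we need. There we also extend a result of Chen and Zou \cite{CZ1} on the irreducibility of full lifts. In Section \ref{sec:small} we show that unitarity is preserved when the Jacquet exponents of $\pi$ along one line of characters are small. The argument applies the signature method of Vogan \cite{Vo} and Barbasch--Moy \cite{BM} to a regularization of Li's form. Section \ref{sec:boundary} treats the boundary value of the exponents by means of a complementary series. In Section \ref{sec:rank} we bound the exponents of representations of large rank, using Howe's restriction to Jacobi subgroups \cite{Ho} and Oh's estimates \cite{Oh}. Section \ref{sec:unitary} deals with representations of small rank and proves the positive statements. The counterexamples are in Section \ref{sec:non}. They were suggested by the failures of the Adams conjecture found in \cite{Mo,BH2}. Their non-unitarity is detected by the semisimplicity of unitary induction, a standard test (see, for instance, \cite{AM}).

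\section{Preliminaries}\label{sec:prelim}

\subsection{Groups and Witt towers}
We follow the notation of \cite{Ba}. For $\epsilon=\pm1$, let $W=W_n$ be a $(-\epsilon)$-Hermitian space and $V=V_m$ an $\epsilon$-Hermitian space, both of even dimension. Thus $W$ is symplectic when $\epsilon=1$. The isometry groups are $G=G(W)$ and $H=H(V)$, and $\chi_W,\chi_V$ are the discriminant characters. Everything said about $G$ applies to $H$ with the roles exchanged.

We denote by $r$ the Witt index of $W$ and put $d=n-2r$. There are two Witt towers of quadratic spaces with a given discriminant character; we call them companions. The dimensions of their anisotropic kernels add up to $4$. The stabilizer of a $k$-dimensional isotropic subspace is denoted by $P_k\subset G$ or $Q_k\subset H$. We put $\rho_i=(n+1+\epsilon)/2-i$.

\subsection{Representations}
Representations are smooth, except in Section \ref{sec:rank}, where we also use Hilbert spaces. Induction ($\times$, $\rtimes$) and the Jacquet functors $R_P$ are normalized. For real $x$, the symbol $\nu^x$ denotes the character $\chi_V|\cdot|^x$ when we induce to $G$, and $\chi_W|\cdot|^x$ when we induce to $H$. We write $Z[x,y]$ for the character of $\GL_{y-x+1}(\F)$ contained in $\nu^x\times\nu^{x+1}\times\dots\times\nu^y$.

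The Hermitian dual of $M$ is $M^h$. The covariant involution of \cite{MVW} is $M\mapsto M^\delta$; it satisfies $\pi^\delta\cong\pi^\vee$ for irreducible $\pi$. For irreducible $\pi,\pi_0,\tau_i$ we use without comment that $\pi\hookrightarrow\tau_1\times\dots\times\tau_k\rtimes\pi_0$ if and only if $\tau_1^\vee\times\dots\times\tau_k^\vee\rtimes\pi_0\twoheadrightarrow\pi$ \cite[Lemma 2.2]{AG}.

\subsection{Exponents}
A real number $x$ is an \emph{exponent} of a finite length representation $M$ if $R_{P_1}(M)$ has a subquotient on which $\GL_1(\F)$ acts by $\nu^x$. For $c>0$ we let $\cS_c$ be the category of finite length representations all of whose exponents are $>-c$. It is closed under subquotients, extensions, $M\mapsto M^\delta$ and $M\mapsto M^h$.

The matrix coefficients of a unitary representation $\pi$ are bounded. Hence every character $\mu$ of $\GL_1(\F)$ occurring in $R_{P_1}(\pi)$ satisfies
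\begin{equation}\label{eq:bounded}
|\mu|=|\cdot|^y\quad\text{with } y\geq-\rho_1.
\end{equation}

We recall the basic properties of derivatives; see \cite[Theorem 3.1]{CZ1}.

\begin{Lem}\label{lem:der}
Let $\pi$ be irreducible and $x\neq0$.
\begin{enumerate}[(i)]
\item We have $\pi\hookrightarrow(\nu^x)^{\times e}\rtimes\pi_0$ for some $e\geq0$ and some irreducible $\pi_0$ which does not have the exponent $x$.
\item If the generalized $\nu^x$-eigenspace of $R_{P_1}(\pi)$ is non-zero and does not itself have the exponent $x$, then it is irreducible.
\item For every $e$, the representation $(\nu^x)^{\times e}\rtimes\pi$ has a unique irreducible subrepresentation and a unique irreducible quotient.
\end{enumerate}
\end{Lem}

\begin{Lem}\label{lem:standard}
Let $L\in\cS_c$ be irreducible, with standard module $\delta_1|\cdot|^{s_1}\times\dots\times\delta_k|\cdot|^{s_k}\rtimes T$. Then
\[
M_t=\delta_1|\cdot|^{ts_1}\times\dots\times\delta_k|\cdot|^{ts_k}\rtimes T
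\]
lies in $\cS_c$ for all $t\in[0,1]$.
\end{Lem}

\begin{proof}
By the geometric lemma and Casselman's criterion, a negative exponent of $M_t$ equals $-p$, where some $\delta_i|\cdot|^{ts_i}$ is attached to a segment $[\nu^p,\nu^y]$. The lower end $p$ increases with $t$, so we may take $t=1$. Choose such a segment with $p$ maximal. The factors to its left are not linked to it, so it can be moved to the front. Hence $-p$ is an exponent of $L$, and $p<c$.
\end{proof}

\section{Theta correspondence}\label{sec:theta}

\subsection{The lifts}
Fix an additive character $\psi$ of $\F$, and let $\omega$ be the Weil representation of $G\times H$. The level of the pair is the odd integer $l=n+\epsilon-m$. For a representation $M$ of $G$ we put
\[
\Theta_l(M)=(\omega\otimes M^\delta)_G ,
\]
and we take this to be $0$ if the target tower has no space of the required dimension. For irreducible $\pi$ this is the full theta lift. It has finite length, and its unique irreducible quotient (or $0$) is $\theta_l(\pi)$. If $\sigma=\theta_l(\pi)\neq0$, then $\pi=\theta_{-l}(\sigma)$. Complex conjugation of $\omega$ shows that $\sigma$ is Hermitian whenever $\pi$ is.

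Put $\omega^+=\omega$. Let $\omega^-$ be the Weil representation for the companion target tower if $G$ is symplectic, and $\omega\otimes\det_G$ if $G$ is orthogonal. We write $\Theta^\pm_l$ for the lifts defined by $\omega^\pm$, in either direction. Kudla's persistence principle says that $\Theta^\pm_l(\pi)\neq0$ implies $\Theta^\pm_{l-2}(\pi)\neq0$. The conservation relation \cite{SZ} says that, for every odd $l$,
\begin{equation}\label{eq:cons}
\Theta^{\pm}_l(\pi)\neq0\iff\Theta^{\mp}_{-l}(\pi)=0.
\end{equation}

\subsection{Kudla's filtration}
The following facts are read off from Kudla's filtration \cite[Theorem 2.8]{Ku}, \cite[Theorem 5.1]{AG}. Let $\omega_{m,n}$ have level $l$, and let $\Sigma_1=C_c^\infty(\GL_1(\F))$, twisted by $\chi_V\boxtimes\chi_W$. There are exact sequences
\begin{align}
0\to\mathrm{Ind}_{Q_1}^{H}(\Sigma_1\otimes\omega_{m-2,n-2})\to R_{P_1}(\omega_{m,n})&\to\nu^{(1-l)/2}\otimes\omega_{m,n-2}\to0,\label{eq:KP}\\
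0\to\mathrm{Ind}_{P_1}^{G}(\Sigma_1\otimes\omega_{m-2,n-2})\to R_{Q_1}(\omega_{m,n})&\to\nu^{(1+l)/2}\otimes\omega_{m-2,n}\to0.\label{eq:KQ}
\end{align}
More generally, $R_{Q_k}(\omega_{m,n})$ has the quotient $Z[\frac{l+1}{2},\frac{l-1}{2}+k]\otimes\omega_{m-2k,n}$. Frobenius reciprocity gives the next lemma.

\begin{Lem}\label{lem:kudla}
Let $\pi$ be irreducible.
\begin{enumerate}[(i)]
\item If $x\neq(l-1)/2$, then $\Theta_l(\nu^x\rtimes M)\cong\nu^x\rtimes\Theta_l(M)$ for every $M$.
\item A character of $\GL_1(\F)$ occurring in $R_{Q_1}(\Theta_l(\pi))$ either equals $\chi_V\chi_W\mu$ with $\mu$ occurring in $R_{P_1}(\pi)$, or equals $\nu^{(l+1)/2}$. The second alternative is needed only if $\Theta_{l+2}(\pi)\neq0$.
\item If $\Theta_l(\pi)$ is irreducible and $\theta_{l+2k}(\pi)\neq0$, then
\[
\Theta_l(\pi)\hookrightarrow Z[\tfrac{l+1}{2},\tfrac{l-1}{2}+k]\rtimes\theta_{l+2k}(\pi).
\]
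\end{enumerate}
\end{Lem}

Chen and Zou proved the first two assertions below when $\nu^{\pm c}$ does not occur in the cuspidal support of $\pi$ and $l\neq3$ \cite[Proposition 5.1, Theorem 6.1]{CZ1}. We need them under a hypothesis on the exponents alone.

\begin{Prop}\label{prop:irr}
Let $l>0$ and $c=(l+1)/2$, and let $\omega$ have level $-l$. If $\pi\in\cS_c$ is irreducible, then $H_i(G,\omega\otimes\pi^\delta)=0$ for $i>0$, and $\Theta_{-l}(\pi)$ is zero or irreducible. Moreover $\Theta_{-l}(\pi)\in\cS_c$.
\end{Prop}

\begin{proof}
The last assertion follows from Lemma \ref{lem:kudla}(ii). The other two hold for large $l$ by \cite{CZ1}, and we descend from $l+2$ to $l$. Let $\omega'$ have level $-l-2$. Tensor the sequence \eqref{eq:KQ} for $\omega'$ with $\pi^\delta$ and take $G$-homology. The group $\GL_1(\F)\subset Q_1$ acts on the homology of the first term through its action on $R_{P_1}(\pi)$, so $\nu^{-c}$ does not occur there. It acts on the third term by $\nu^{-c}$. Hence $H_i(G,\omega\otimes\pi^\delta)$ is the generalized $\nu^{-c}$-eigenspace of $R_{Q_1}(H_i(G,\omega'\otimes\pi^\delta))$. This gives the vanishing for $i>0$. For $i=0$, apply Lemma \ref{lem:der}(ii) to $\Theta_{-l-2}(\pi)$.
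\end{proof}

\subsection{Degenerate principal series}
Let $k\geq0$ and $W'=W\oplus\Hy^k$. Let $I_k(s)$ be the representation of $G(W'\oplus(-W))$ induced from the character $\chi_V|\det|^s$ of the Siegel parabolic subgroup. For odd $l$, let $H^\pm$ be the target group of $\Theta^\pm_{-l}$. Let $\cR^\pm_k(l)$ be the space of $H^\pm$-coinvariants in the corresponding Weil representation of $G(W'\oplus(-W))\times H^\pm$; it is $0$ if there is no such group. On restricting to $G(W')\times G$ we have
\begin{equation}\label{eq:double}
(\cR_k^\pm(l)\otimes M)_G\cong\Theta^\pm_{l-2k}\bigl(\Theta^\pm_{-l}(M)\bigr).
\end{equation}
By a theorem of Rallis, $\cR^\pm_k(l)$ embeds in $I_k(\frac{l-k}{2})$. The structure of these representations is due to Kudla--Rallis and Yamana \cite{KR,Ya}; see also \cite[\S7]{GI}.

\begin{Thm}\label{thm:KR}
\begin{enumerate}[(i)]
\item For real $s$, $I_k(s)$ is irreducible unless $2s+k$ is an odd integer.
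\item If $k$ is odd, then $I_k(0)=\cR^+_k(k)\oplus\cR^-_k(k)$.
\item If $l>k$, then $I_k(\frac{l-k}2)=\cR^+_k(l)+\cR^-_k(l)$. Furthermore, $\cR^\pm_k(2k-l)$ is a quotient of $\cR^\pm_k(l)$, and $I_k(\frac{l-k}2)/\cR^\pm_k(l)\cong\cR^\mp_k(2k-l)$.
\end{enumerate}
\end{Thm}

The orbits of $G(W')\times G$ give a filtration of $I_k(s)$ \cite{Ku}. The bottom piece, which comes from the open orbit, is induced from $\chi_V|\det|^s\otimes C_c^\infty(G)$. The other pieces are indexed by $1\leq t\leq r$. On the side of $G$ they are induced from $P_t$, with $\GL_t(\F)$ acting by $\chi_V|\det|^{s+(k+t)/2}$.

\begin{Lem}\label{lem:open}
Let $s$ be real, and suppose that all exponents of $M$ are $>-s-\frac{k+1}2$. Then the bottom piece induces an isomorphism
\[
\chi_V|\det|^s\rtimes M\cong(I_k(s)\otimes M)_G.
\]
\end{Lem}

\begin{proof}
Suppose that the $t$-th piece, tensored with $M$, has non-zero homology. Then $R_{P_t}(M)$ has a constituent whose $\GL_t$-part has the cuspidal support of $\chi_V|\det|^{-s-(k+t)/2}$. This produces an exponent $\leq-s-\frac{k+1}2$.
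\end{proof}

\section{Small exponents}\label{sec:small}

From now on $l$ is a positive odd integer and $c=(l+1)/2$. In this section $\omega$ has level $-l$, and we prove the following.

\begin{Thm}\label{thm:small}
If $\pi\in\cS_c$ is irreducible and unitary, then $\Theta_{-l}(\pi)$ is zero, or irreducible and unitary.
\end{Thm}

Since $M\mapsto M^\delta$ preserves $\cS_c$ and unitarity, we may work with $(\omega\otimes M)_G$. For a compact open subgroup $K\subset H$ put $E_K(M)=(\omega^K\otimes M)_G$. By Proposition \ref{prop:irr}, this is an exact functor from $\cS_c$ to finite-dimensional vector spaces.

\begin{Lem}\label{lem:euler}
Let $M_i\in\cS_c$ and $a_i\in\mathbb{Z}$. If the virtual representation $\sum a_iM_i$ restricts to zero on every compact open subgroup of $G$, then $\sum a_i\dim E_K(M_i)=0$.
\end{Lem}

\begin{proof}
We first note that each Bernstein component of $\omega^K$ is finitely generated. By Bernstein's theory it suffices to check this for the cuspidal part and for the proper Jacquet modules. For the former it holds because full lifts are admissible. For the latter it follows from Kudla's filtration by induction on $n$.

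Each component therefore has a finite resolution by finitely generated projective modules. By the abstract Selberg principle (\cite{BB}; see \cite{HN} for any group acting properly on a building), such a projective module $X$ satisfies $\dim(X\otimes M)_G=\mathrm{tr}\,M(f_X)$ for all admissible $M$, with $f_X\in C_c^\infty(G)$ supported on compact elements. The character of $\sum a_iM_i$ vanishes on such functions. Finally, $\dim E_K(M_i)$ is the Euler characteristic of the resolution, by Proposition \ref{prop:irr}.
\end{proof}

\subsection{The invariant form}
Put $I=I_0(l/2)$, viewed as a space of functions on the open orbit $G$. It contains $C_c^\infty(G)$. By Theorem \ref{thm:KR}(iii) it is spanned by the matrix coefficients of $\omega^+$ and $\omega^-$, so it is stable under $f^*(g)=\overline{f(g^{-1})}$.

Let $M\in\cS_c$. By Lemma \ref{lem:open}, the action of $C_c^\infty(G)$ on $M$ extends uniquely to a $G\times G$-equivariant map $f\mapsto M(f)$ on $I$. By uniqueness, $M(f)$ is natural in $M$, and its adjoint is $M^h(f^*)$. For $\phi,\phi'\in\omega$ put $f_{\phi,\phi'}(g)=\langle\omega(g)\phi,\phi'\rangle$. The formula
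\begin{equation}\label{eq:form}
\langle\phi\otimes v,\phi'\otimes v'\rangle=\langle M(f_{\phi,\phi'})v,v'\rangle\qquad(v\in M,\ v'\in M^h)
\end{equation}
defines a natural $H$-invariant sesquilinear pairing of $(\omega\otimes M)_G$ with $(\omega\otimes M^h)_G$. In particular, an invariant Hermitian form on $M$ gives one on $(\omega\otimes M)_G$.

\begin{Lem}\label{lem:form}
\begin{enumerate}[(i)]
\item The pairing of $E_K(M)$ with $E_K(M^h)$ is perfect for all $M\in\cS_c$.
\item If $T$ is irreducible and tempered, with a positive form, then the form on $E_K(T)$ is positive definite.
\item For a family $M_t$ as in Lemma \ref{lem:standard}, realized on a fixed space, $M_t(f)v$ is analytic in $t\in[0,1]$.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) By exactness we may assume that $M$ is irreducible and $(\omega\otimes M)_G\neq0$. The lifts are irreducible, so it suffices to show that the pairing is non-zero. Otherwise $f\mapsto M(f)$ vanishes on $\cR_0^+(l)$. It then factors through $\cR^-_0(-l)$, by Theorem \ref{thm:KR}(iii). So $\Theta^-_l(M^\delta)$ and $\Theta^+_{-l}(M^\delta)$ are both non-zero, contrary to \eqref{eq:cons}.

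(ii) Here $\int_Gf(g)T(g)\,dg$ converges for all $f\in I$, so it equals $T(f)$, and \eqref{eq:form} is Li's form. This form is positive semidefinite by \cite[Theorem A.5]{HLS}. Now use (i).

(iii) Let $f$ be fixed by a compact open subgroup $K'$ of the first factor of $G\times G$. The filtration of $I$ shows that $I^{K'}$ is finitely generated over the second factor. Choose a finite presentation $X_1\to X_0\to I^{K'}$ by projective modules. The spaces $(X_i\otimes M_t)_G$ form analytic vector bundles of finite rank, and $M_t^{K'}$ maps isomorphically onto the cokernel of $(X_1\otimes M_t)_G\to(X_0\otimes M_t)_G$ for every $t$. So $M_t(f)v$ is found by solving a surjective linear system with analytic coefficients.
\end{proof}

\subsection{Signatures}
By a \emph{test functor} $E$ we mean either some $E_K$, or $\Hom_{K'}(\tau,-)$ for an irreducible representation $\tau$ of a compact open subgroup $K'\subset G$. Let $N\in\cS_c$ carry a non-degenerate invariant Hermitian form. Then $E(N)$ carries a non-degenerate Hermitian form. We write $\sg_E(N)$ for its signature, the number of positive squares minus the number of negative ones.

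\begin{Lem}\label{lem:vogan}
For each such $N$ there are irreducible tempered representations $T_i$ and integers $a_i$, finite in number and independent of $E$, such that
\[
\sg_E(N)=\sum a_i\dim E(T_i)
\]
for every test functor $E$.
\end{Lem}

\begin{proof}
This is the induction of \cite{Vo,BM}; we check that it applies to $E_K$. Since $E$ is exact, replacing $N$ by $L^\perp/L$ for an isotropic subrepresentation $L$ does not change $\sg_E$. So the statement for $N$ follows from the statement for its Hermitian constituents, and we may assume that $N=L$ is irreducible. If $L$ is tempered, use Lemma \ref{lem:form}(ii).

Otherwise consider the family $M_t\in\cS_c$ of Lemma \ref{lem:standard}. As $L$ is Hermitian, the long intertwining operator, suitably normalized, gives an analytic family of invariant Hermitian forms $F_t$ on $M_t$, $0\leq t\leq1$. They are non-degenerate for all but finitely many $t$. For $t>0$, the quotient of $M_t$ by the radical of $F_t$ is the Langlands quotient.

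Fix $t_0$. Let $M^0\supset M^1\supset\cdots$ be the Jantzen filtration of $M_{t_0}$, and give $N_j=M^j/M^{j+1}$ its non-degenerate form. We claim that, for $t\neq t_0$ near $t_0$,
\begin{equation}\label{eq:jantzen}
\sg_E(M_t)=\sum_j\mathrm{sign}(t-t_0)^j\,\sg_E(N_j).
\end{equation}
For $E=\Hom_{K'}(\tau,-)$ this is the usual formula. Let $E=E_K$. Choose a basis of each $E(N_j)$, and lift it to $\omega^K\otimes M^j$. Extend each vector $v\in M^j$ that occurs to an analytic family $v(t)$ such that $F_t(v(t),\cdot)$ is divisible by $(t-t_0)^j$. By Lemma \ref{lem:form}(iii), the Gram matrix of the resulting elements of $E(M_t)$ is analytic. Its $(j,j')$ block is divisible by $(t-t_0)^{\max(j,j')}$. By naturality, the leading term of its $(j,j)$ block is the form on $E(N_j)$. So the matrix is non-degenerate for $t\neq t_0$, and its signature is the right side of \eqref{eq:jantzen}. Its size is $\dim E(M_{t_0})$, which equals $\dim E(M_t)$ by Lemma \ref{lem:euler}. This proves \eqref{eq:jantzen}.

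Now apply \eqref{eq:jantzen} at $t_0=1$, at the interior points where $F_t$ degenerates, and at $t_0=0$. This writes $\sg_E(L)$ as an integral combination, independent of $E$, of terms of two kinds. The first come from the layers at $t_0=0$, which are tempered. The second come from layers $N_j$ with $j\geq1$ at points $t_0>0$.

A constituent of a layer of the second kind has the infinitesimal character of $M_{t_0}$ and a strictly shorter Langlands exponent \cite[Chapter XI]{BW}. Hence the real part of the infinitesimal character of its tempered inducing datum is strictly longer than that of $L$. Within a Bernstein component this length takes finitely many values, so the induction ends.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Give $\pi$ its positive form and apply Lemma \ref{lem:vogan}. For $E=\Hom_{K'}(\tau,-)$ we have $\sg_E(\pi)=\dim E(\pi)$. Thus $\pi-\sum a_iT_i$ restricts to zero on every compact open subgroup. By Lemma \ref{lem:euler},
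\[
\dim E_K(\pi)=\sum a_i\dim E_K(T_i)=\sg_{E_K}(\pi)
\]
for every $K$. So the form on $(\omega\otimes\pi)_G$ is positive definite.
\end{proof}

\section{The boundary exponent}\label{sec:boundary}

To reach the exact threshold in Theorem \ref{thm:main} we must allow the exponent $-c$. The form \eqref{eq:form} is then not available, and we argue differently. In this section $G$ is symplectic.

\begin{Thm}\label{thm:boundary}
Let $\pi$ be irreducible and unitary, with all exponents $\geq-c$. Assume that $\pi$ embeds in no representation of the form $\nu^{-c}\times\nu^{-c-1}\rtimes\pi_1$ with $\pi_1$ irreducible. Then $\theta_{-l}(\pi)$ is zero or unitary.
\end{Thm}

\begin{proof}
Let $\sigma=\theta_{-l}(\pi)\neq0$. By Theorem \ref{thm:small} we may assume that $-c$ is an exponent of $\pi$. By Lemma \ref{lem:kudla}(ii), $\sigma\in\cS_{c+1}$. We shall show that $Z[-c,c]\rtimes\sigma$ is irreducible and unitary.

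\medskip
\noindent\underline{Step 1: $\theta_{l+2}(\sigma)\neq0$.}
Write $\pi\hookrightarrow(\nu^{-c})^{\times e}\rtimes\pi_0$ as in Lemma \ref{lem:der}(i), with $e\geq1$. We claim that $\pi_0\in\cS_c$. Suppose that $\pi_0\hookrightarrow\nu^{-x}\rtimes\pi_1$ with $x>c$. If $x\neq c+1$, then $\nu^{-x}$ commutes with $\nu^{-c}$, and $-x$ is an exponent of $\pi$. If $x=c+1$, each constituent of $(\nu^{-c})^{\times e}\times\nu^{-c-1}$ has the form $\tau\times(\nu^{-c})^{\times(e-1)}$, where $\tau$ embeds in $\nu^{-c}\times\nu^{-c-1}$ or in $\nu^{-c-1}\times\nu^{-c}$. All these cases contradict the hypotheses.

Put $\sigma_0=\Theta_{-l}(\pi_0)$. By Lemma \ref{lem:kudla}(i), $(\nu^c)^{\times e}\rtimes\sigma_0\twoheadrightarrow\sigma$. So $\sigma_0$ and $\sigma_1=\Theta_{-l-2}(\pi_0)$ are non-zero, and they are irreducible by Proposition \ref{prop:irr}. Lemma \ref{lem:kudla}(iii) gives $\nu^c\rtimes\sigma_0\twoheadrightarrow\sigma_1$. By Lemma \ref{lem:der}(iii), $\sigma$ is therefore a quotient of
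\[
(\nu^c)^{\times(e-1)}\rtimes\sigma_1\cong\Theta_{-l-2}\bigl((\nu^c)^{\times(e-1)}\rtimes\pi_0\bigr).
\]
Hence $\sigma$ is a subquotient of $\Theta_{-l-2}(\tau)$ for some constituent $\tau$ of $(\nu^c)^{\times(e-1)}\rtimes\pi_0$. Since $\tau\in\cS_{c+1}$, this lift is irreducible. So $\sigma=\theta_{-l-2}(\tau)$, as required.

\medskip
\noindent\underline{Step 2: $\Pi=\Theta_{-l-2}(\sigma)$ is unitary.}
By persistence and Proposition \ref{prop:irr}, $\Pi$ is irreducible and lies in $\cS_{c+1}$. Put $k=l+1$, and let $Y_s=\chi_V|\det|^s\rtimes\pi$ be induced from $\GL_k(\F)\times G$. Lemma \ref{lem:kudla}(iii) gives
\[
\Pi\hookrightarrow Z[-c,c-1]\rtimes\pi=Y_{-1/2}.
\]
The constituents at the end of a complementary series are unitary \cite{Ta}. So it suffices to show that $Y_s$ is unitary for $|s|<1/2$.

For such $s$, Lemma \ref{lem:open} gives $(I_k(s)\otimes\pi)_G\cong Y_s$. This isomorphism is realized by the doubling integral. The integral is meromorphic in $s$, and it has no pole in the interval, since the leading term at a pole would vanish on the bottom piece. As $k$ is even, $I_k(s)$ is irreducible by Theorem \ref{thm:KR}(i). After normalization, the intertwining operators $I_k(s)\to I_k(-s)$ thus form an analytic family of isomorphisms, which is scalar at $s=0$.

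We obtain an analytic family of isomorphisms $Y_s\to Y_{-s}=Y_s^h$, scalar at $s=0$. For generic $s$ the geometric lemma shows that $\Hom(Y_s,Y_{-s})$ has dimension one. After rescaling, we therefore have a continuous family of non-degenerate invariant Hermitian forms on $Y_s$. It is definite at $s=0$, hence on the whole interval.

\medskip
\noindent\underline{Step 3: $\sigma$ is unitary.}
Apply Theorem \ref{thm:KR}(ii), Lemma \ref{lem:open} and \eqref{eq:double} to $H$, with $k=l+2$:
\begin{equation}\label{eq:split}
Z[-c,c]\rtimes\sigma\cong\Theta^+_{-l-2}\Theta^+_{-l-2}(\sigma)\oplus\Theta^-_{-l-2}\Theta^-_{-l-2}(\sigma).
\end{equation}
By Step 1 and \eqref{eq:cons}, the second summand is zero. The first is $\Theta_{-l-2}(\Pi)$, which is irreducible and unitary by Step 2 and Theorem \ref{thm:small}. Now $\sigma$ is Hermitian because $\pi$ is, and $Z[-c,c]$ is a unitary character. So the form on $\sigma$ induces a non-zero invariant form on the left side of \eqref{eq:split}. That form must be definite, and hence so is the form on $\sigma$.
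\end{proof}

Note that \eqref{eq:split} holds for every $\sigma\in\cS_{c+1}$, and for both types of $H$.

\section{Interlude: rank and exponents}\label{sec:rank}

Fix a flag $X_1\subset\dots\subset X_r$ of isotropic subspaces of $W$. Let $N_k$ be the unipotent radical of $P_k$. Let $Z_k\subset N_k$ be the central subgroup $\mathrm{Sym}^2X_k$ if $\epsilon=1$, and $\Lambda^2X_k$ if $\epsilon=-1$. Its characters $\psi_\beta$ are indexed by symmetric, respectively alternating, forms $\beta$ on $X_k$. A smooth representation has \emph{rank at least $k$} if it has non-zero $(Z_k,\psi_\beta)$-coinvariants for some non-degenerate $\beta$.

A unitary representation is \emph{$R$-large} if its spectral measure for $Z_r$ is concentrated on forms of rank $\geq R$. This measure is quasi-invariant under $\GL(X_r)$. Hence, for $k\leq R$ (with $k$ even if $\epsilon=-1$), the spectral measure for $Z_k$ is concentrated on non-degenerate forms. In particular the smooth vectors have rank at least $k$.

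By the Stone--von Neumann theorem, a representation of $G(W_{n-2k})\ltimes N_k$ on which $Z_k$ acts by a non-degenerate $\psi_\beta$ has the form $\omega_\beta\otimes\Pi$. Here $\omega_\beta$ is a Weil representation, and $\Pi$ is a representation of $G(W_{n-2k})$, or a genuine representation of its double cover if $k$ is odd. Completing the square shows that the representations $\Pi$ arising in this way from an $R$-large representation are $(R-k)$-large. For these facts and the next theorem see \cite{Ho,Li2}.

\begin{Thm}[Howe, Li]\label{thm:HL}
Let $\pi$ be irreducible and unitary. Let $R\leq r$ if $\epsilon=1$, and let $R\leq r-2$ be even if $\epsilon=-1$. If $\pi$ is not $R$-large, then $\pi\cong\eta\otimes\theta(\pi',W)$. Here $\eta$ is a character of $G$, and $\pi'$ is an irreducible unitary representation of $H(V')$ for a space $V'$ of even dimension $k<R$.
\end{Thm}

\begin{Lem}\label{lem:drop}
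\begin{enumerate}[(i)]
\item Let $\mu$ be a character of $\GL_1(\F)$. If $\mu\rtimes M$ has rank at least $k+2$, then $M$ has rank at least $k$.
\item Let $\epsilon=1$ and let $k<r$ be odd. A representation of $G$ of rank at least $k$ has rank at least $k+1$.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) Let $X=X_{k+2}$, and let $\beta$ be a non-degenerate form on $X$ for which the coinvariants are non-zero. View $\mu\rtimes M$ as the sections of a sheaf on the variety of isotropic lines. By the localization principle \cite[Theorem 6.9]{BZ}, there is a line $\ell$ whose stabilizer in $Z_{k+2}$ has non-zero $\psi_\beta$-coinvariants on the fibre at $\ell$. If $\ell\subset X$, the subgroup $\ell\cdot X$ acts trivially on the fibre, which is impossible since $\beta$ is non-degenerate. So $X\cap\ell^\perp$ embeds in $\ell^\perp/\ell$ as an isotropic subspace. It has codimension at most one in $X$, so $\beta$ has rank at least $k$ on it.

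(ii) Write the non-zero coinvariants as $\omega_\beta\otimes\Pi$. If the rank were not at least $k+1$, the long root subgroups would act trivially on $\Pi$. They generate the metaplectic group, and $\Pi$ is genuine, a contradiction.
\end{proof}

For $t\in\F^\times$, let $a_j(t)\in G(W_{n-2k})$ act by $t$ on a $j$-dimensional isotropic subspace, by $t^{-1}$ on a dual one, and trivially on their orthogonal complement.

\begin{Lem}\label{lem:transfer}
Let $\pi$ be irreducible, unitary and $R$-large. Let $k\leq R$ be even and $j\leq r-k$. Suppose that $\pi\hookrightarrow\mu_1\times\dots\times\mu_j\rtimes\pi_1$, where $\pi_1$ is irreducible of rank at least $k$, and $|\mu_1\cdots\mu_j|=|\cdot|^{-x}$. Then some $(R-k)$-large unitary representation of $G(W_{n-2k})$ has a smooth matrix coefficient $\Phi$ such that
\[
\Phi(a_j(t))\neq o\bigl(|t|^{\rho_1+\dots+\rho_j-x-jk/2}\bigr)\qquad(t\to0).
\]
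\end{Lem}

\begin{proof}
Let $P$ be the parabolic subgroup defined by $a_j$. Its Levi factor contains $Z_k$ and $\GL(X_k)$. Choose $v\in\pi$ whose image in $R_P(\pi)$ lies in the generalized eigenspace of $\mu_1\cdots\mu_j$ and survives in the $(Z_k,\psi_\beta)$-coinvariants, for some non-degenerate $\beta$. Let $K_0\subset\GL(X_k)$ be a compact open subgroup fixing $v$. The orbit $B=K_0\beta$ is compact and open. Replace $v$ by its spectral projection to $B$; its image in $R_P(\pi)$ is still non-zero.

By Casselman's theorem on asymptotics, there is $w\in\pi$ with
\[
\langle\pi(a_j(t))v,w\rangle\neq o(|t|^{\rho_1+\dots+\rho_j-x}).
\]
Since $K_0$ and $Z_k$ commute with $a_j(t)$, we may assume that $w$ is also fixed by $K_0$ and has spectrum in $B$.

Let $J=G(W_{n-2k})\ltimes N_k$. By the imprimitivity theorem, the part of the Hilbert space with spectrum in $B$ is induced, as a representation of $K_0J$, from a representation of $\mathrm{Stab}_{K_0}(\beta)J$. On $J$ the latter has the form $\omega_\beta\otimes\Pi$. Our $K_0$-fixed vectors correspond to vectors of $\omega_\beta\otimes\Pi$ with the same matrix coefficient on $G(W_{n-2k})$. These are fixed by an open subgroup of $J$, and $\omega_\beta$ is admissible for $N_k$. So they are finite sums of tensors of smooth vectors. The smooth matrix coefficients of $\omega_\beta$ are $O(|t|^{jk/2})$ at $a_j(t)$, and the lemma follows.
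\end{proof}

We combine this with Oh's uniform bound \cite[Theorem 1.1]{Oh}. Take a unitary representation of an almost simple group of split rank at least $2$, without vectors fixed by all unipotent elements. Its smooth matrix coefficients at a dominant element $a$ are $O(\prod_\alpha|\alpha(a)|^{-1/2+\varepsilon})$ for every $\varepsilon>0$, where $\alpha$ runs over any strongly orthogonal system of positive roots. We use $\{2e_1,2e_2\}$ for $\Sp_4$ and $\{e_1\pm e_2\}$ for orthogonal groups. In both cases the coefficients at $a_1(t)$ are $O(|t|^{1-\varepsilon})$.

\begin{Prop}\label{prop:large}
Let $\pi$ be irreducible and unitary, and let $-x$ be an exponent of $\pi$.
\begin{enumerate}[(i)]
\item Let $\epsilon=1$ and let $\pi$ be $r$-large. If $r$ is odd, then $x<(r+1)/2$. If $r$ is even, then $x\leq r/2$; moreover $\pi\hookrightarrow\nu^{-x_1}\times\nu^{-x_2}\rtimes\pi_2$ with $\pi_2$ irreducible implies $x_1+x_2\leq r$.
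\item Let $\epsilon=-1$, and let $\pi$ be $R$-large for an even $R$ with $2\leq R\leq r-2$. Then $x\leq\rho_1-R/2$.
\end{enumerate}
\end{Prop}

\begin{proof}
Write $\pi\hookrightarrow\nu^{-x}\rtimes\pi_1$ with $\pi_1$ irreducible.

First consider (ii), or (i) with $R=r$ even. By Lemma \ref{lem:drop}(i), $\pi_1$ has rank at least $k=R-2$. Lemma \ref{lem:transfer} and Oh's bound give $\rho_1-x-k/2\geq1$, that is, $x\leq\rho_1-R/2$. For $\epsilon=1$ we have $\rho_1=r$, so $x\leq r/2$.

Next let $\epsilon=1$ and let $r$ be odd. By both parts of Lemma \ref{lem:drop}, $\pi_1$ has rank at least $k=r-1$. The matrix coefficients of a $1$-large representation of $\SL_2(\F)$ tend to zero, by the Howe--Moore theorem. So $r-x-k/2>0$.

It remains to bound $x_1+x_2$. If $r=2$, Oh's bound gives $3-(x_1+x_2)\geq2$. Let $r\geq4$ be even. By Lemma \ref{lem:drop}(i), $\pi_2$ has rank at least $k=r-4$. Lemma \ref{lem:transfer} with $j=2$ produces a $4$-large representation of $\Sp_8(\F)$. Its restriction to $\Sp_4(\F)$ is a sum of representations $\omega_\beta\otimes\Pi$, with $\beta$ binary and $\Pi$ without invariant vectors.

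The smooth matrix coefficients of $\omega_\beta$, and by Oh's bound those of $\Pi$, lie in $L^{4+\varepsilon}$. The restriction is therefore tempered, and its smooth coefficients at $a_2(t)$ are $O(|t|^{3-\varepsilon})$ \cite{CHH}. Hence $(2r-1)-(x_1+x_2)-(r-4)\geq3$.
\end{proof}

\section{Unitary lifts}\label{sec:unitary}

The exponents of a representation of small rank can be large. For these representations we exchange the order of two theta lifts.

\begin{Prop}\label{prop:singular}
Let $\pi=\eta\otimes\theta(\pi',W)$ be as in Theorem \ref{thm:HL}, with $k=\dim V'$. If $k+d\leq l-1$, then $\theta_{-l}(\pi)$ is zero or unitary.
\end{Prop}

\begin{proof}
Assume that $\theta_{-l}(\pi)\neq0$. Put $b=n+\epsilon-k$, so that $\pi=\eta\otimes\theta_{-b}(\pi')$. By \eqref{eq:bounded}, the characters in the $\GL_1$-Jacquet module of $\pi'$ have absolute value $|\cdot|^y$ with $y\geq-k/2>-c$. In particular $\pi'\in\cS_c$.

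By Theorem \ref{thm:small} we may assume that $\pi\notin\cS_c$. Lemma \ref{lem:kudla}(ii) then shows that $(b-1)/2\geq c$, so $b>l$, and that $\eta\chi_{V'}=\chi_V$ on $\GL_1(\F)$. If $\epsilon=1$, then $\eta=1$, and $V'$ lies in the tower of $V$ or in its companion. If $\epsilon=-1$, then $\eta$ is $1$ or $\det$. In either case the second possibility would mean $\Theta^-_b(\pi)\neq0$, which contradicts \eqref{eq:cons} and persistence. Thus $V'$ lies in the tower of $V$, and $\pi=\Theta_{-b}(\pi')$ by Proposition \ref{prop:irr}.

Let $W''$ be the space of dimension $k-\epsilon+l$ in the tower of $W$. Since $k+d\leq l-1$, this space exists and has Witt index at least $k$. So $\pi''=\Theta_{-l}(\pi')$ is a lift in the stable range, and is non-zero. It is irreducible and unitary, and lies in $\cS_c$. It occurs with $V'$, hence also with $V$, where the level is $-b$. By Theorem \ref{thm:small}, the representation $\sigma=\Theta_{-b}(\pi'')$ of $H(V)$ is irreducible and unitary.

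We have $V=V'\oplus\Hy^j$ with $j=(b+l)/2<b$. Apply Theorem \ref{thm:KR}(iii) to the group $H(V')$: the representation $\cR_j^+(l)$ is a quotient of $\cR^+_j(b)$. By \eqref{eq:double},
\[
\Theta_{-l}(\pi)=\Theta_{-l}\Theta_{-b}(\pi')\twoheadrightarrow\Theta_{-b}\Theta_{-l}(\pi')=\sigma.
\]
Hence $\theta_{-l}(\pi)=\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Here $l=m-n-1$ is positive, and $2m\geq3n$ means $r\leq l+1$.

Suppose that $\pi$ is not $r$-large. Theorem \ref{thm:HL} applies with an even $k\leq r-1\leq l$. As $l$ is odd, $k\leq l-1$, and we use Proposition \ref{prop:singular}.

Suppose that $\pi$ is $r$-large. If $r$ is odd, then $r\leq l$. By Proposition \ref{prop:large}(i) we have $\pi\in\cS_c$, and we use Theorem \ref{thm:small}. If $r$ is even, then $r\leq2c$, and Proposition \ref{prop:large}(i) gives both hypotheses of Theorem \ref{thm:boundary}.
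\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orth}(i)]
Here $l=m-n+1$, and the hypothesis means $r+d=n-r\leq l-1$. If $r\leq3$, then $\rho_1\leq(n-r+1)/2<c$, so $\pi\in\cS_c$ by \eqref{eq:bounded}.

Let $r\geq4$, and let $R$ be the even integer with $r-3\leq R\leq r-2$. If $\pi$ is $R$-large, then $\pi\in\cS_c$ by Proposition \ref{prop:large}(ii), because $\rho_1-R/2\leq(n-r+1)/2<c$. In these cases we use Theorem \ref{thm:small}. If $\pi$ is not $R$-large, we use Theorem \ref{thm:HL} and Proposition \ref{prop:singular}.
\end{proof}

\begin{Rem}
By \eqref{eq:cons}, when $2m\geq3n$ every irreducible unitary representation of $\Sp(W)$ has a non-zero lift to at least one of the two spaces of dimension $m$ with a given discriminant. Theorem \ref{thm:main} and \cite{BH1} thus produce unitary representations with explicit Langlands data, as in \cite[\S8]{Ba}, from an arbitrary unitary representation and well before the stable range.
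\end{Rem}

\section{Non-unitary lifts}\label{sec:non}

The exchange in Proposition \ref{prop:singular} needs $\Theta_{-l}(\pi')\neq0$. We now show that unitarity is lost when this just fails.

\begin{Prop}\label{prop:non}
Let $V'$ lie in the tower of $V$, and let $\xi\in\cS_c$ be an irreducible unitary representation of $H(V')$. Assume that
\begin{enumerate}[(a)]
\item the first occurrence of $\xi$ in the tower of $W$ is at level $-l-2$;
\item the cuspidal support of $\xi$ contains no $\nu^x$ with $|x|>c$.
\end{enumerate}
Then for every odd $b\geq l+4$ the representation $\pi=\theta_{-b}(\xi)$ is unitary, while $\theta_{-l}(\pi)$ is non-zero and not unitary.
\end{Prop}

\begin{proof}
Put $q=(b-1)/2\geq c+1$ and $\pi_0=\Theta_{-l-2}(\xi)$. By Theorem \ref{thm:small}, $\pi$ and $\pi_0$ are irreducible unitary full lifts. Both occur with $V'$, so by persistence
\[
\sigma=\theta_{-l}(\pi)\neq0,\qquad\sigma_0=\Theta_{-l}(\pi_0)\neq0.
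\]
By (a) and Lemma \ref{lem:kudla}(ii) we have $\pi_0\in\cS_c$. So $\sigma_0$ is irreducible and lies in $\cS_c$. Lemma \ref{lem:kudla}(iii) gives $\pi\hookrightarrow Z[-q,-c-1]\rtimes\pi_0$ and
\begin{equation}\label{eq:sigma0}
\sigma_0\hookrightarrow Z[-c+1,c]\rtimes\xi.
\end{equation}
From the first embedding and Lemma \ref{lem:kudla}(i) we get
\begin{equation}\label{eq:sigma}
\sigma\hookrightarrow\nu^{-q}\times\dots\times\nu^{-c-1}\rtimes\sigma_0.
\end{equation}

\medskip
\noindent\underline{Step 1: both lifts $\Pi^\pm=\Theta^\pm_{-l-2}(\sigma_0)$ are non-zero.}
For $\Pi^+$ this is persistence. By \eqref{eq:sigma0}, $\sigma_0$ is a quotient of $\nu^{c-1}\times\dots\times\nu^{-c}\rtimes\xi$. The character $\nu^c$ does not appear here, and $\Theta_{l+2}^+(\xi)=0$ by (a). So Lemma \ref{lem:kudla}(i) gives $\Theta^+_{l+2}(\sigma_0)=0$, and $\Pi^-\neq0$ by \eqref{eq:cons}.

\medskip
\noindent\underline{Step 2: two constituents of $Z[-c,c]\rtimes\sigma$.}
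By Proposition \ref{prop:irr}, the representations $\Pi^\pm$ are irreducible and lie in $\cS_{c+1}$. By the same proposition and persistence, the representations
\[
\Sigma^\pm=\Theta^\pm_{-l-2}(\Pi^\pm),\qquad T^\pm=\Theta^\pm_{-b}(\Pi^\pm)
\]
are irreducible. By \eqref{eq:split} we have $Z[-c,c]\rtimes\sigma_0=\Sigma^+\oplus\Sigma^-$. Moreover $\Sigma^+\not\cong\Sigma^-$, since by \eqref{eq:cons} no representation occurs at a positive level for both signs. Lemma \ref{lem:kudla}(iii) gives $T^\pm\hookrightarrow Z[-q,-c-1]\rtimes\Sigma^\pm$. Consider
\[
\mathcal{I}=\nu^{-q}\times\dots\times\nu^{-c-1}\rtimes(\Sigma^+\oplus\Sigma^-),\qquad
D^\pm=\nu^{-q}\otimes\dots\otimes\nu^{-c-1}\otimes\Sigma^\pm.
\]
By (b) and \eqref{eq:sigma0}, the cuspidal support of $\Sigma^\pm$ contains no $\nu^x$ with $|x|>c$. So each of $D^\pm$ occurs exactly once in the Jacquet module of $\mathcal{I}$. The constituent of $\mathcal{I}$ which carries $D^\pm$ is $T^\pm$.

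On the other hand, \eqref{eq:sigma} shows that $Z[-c,c]\rtimes\sigma\leq\mathcal{I}$ in the Grothendieck group. By the geometric lemma it also shows that the Jacquet module of $Z[-c,c]\rtimes\sigma$ contains both $D^+$ and $D^-$. Hence $T^+$ and $T^-$ are constituents of $Z[-c,c]\rtimes\sigma$.

\medskip
\noindent\underline{Step 3: conclusion.}
Suppose that $\sigma$ is unitary. Then $Z[-c,c]\rtimes\sigma$ is semisimple, so both $T^\pm$ are quotients of $\nu^c\times\dots\times\nu^{-c}\rtimes\sigma$. We have $\Theta^\pm_b(T^\pm)\neq0$, and $\nu^q$ does not appear in this product. By Lemma \ref{lem:kudla}(i), both $\Theta_b^+(\sigma)$ and $\Theta^-_b(\sigma)$ are non-zero. Since $b>0$, this contradicts \eqref{eq:cons} and persistence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $n<m<3n/2$ and $l=m-n-1$. Write $V=V'\oplus\Hy^{n/2}$, so that $\dim V'=l+1$, and let $\xi$ be the determinant character of $\Ort(V')$. Its only possible exponent is $-(c-1)$, and (b) holds. The trivial character occurs with the zero space, so \eqref{eq:cons} gives (a). The level of $\theta(\xi,W)$ is $-b$ with $b=n-l$. The inequality $2m<3n$ says that $n\geq2l+4$, that is, $b\geq l+4$. So Proposition \ref{prop:non} applies.

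Now let $2\leq m\leq n$, let $V$ be split, and let $\pi$ be trivial. Then $\theta(\pi,V)\neq0$ by persistence. Since $\pi$ is a quotient of $\nu^{n/2}\rtimes1$, Lemma \ref{lem:kudla}(i) shows that $\theta(\pi,V)$ has the exponent $-n/2<-(m-2)/2$. By \eqref{eq:bounded}, applied to $H$, it is not unitary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orth}(ii)]
Here $l=m-n+1$, and the hypothesis means $n+d\geq2l+8$. Let $W^-$ be the anisotropic space in the companion of the tower of $W$; it has dimension $4-d$. Let $\xi$ be the lift at level $-l$ of the trivial representation of $\Ort(W^-)$. It is a representation of $\Sp(V')$, with $\dim V'=3-d+l$.

By persistence and Theorem \ref{thm:small}, $\xi$ is irreducible and unitary, and it lies in $\cS_c$. By Lemma \ref{lem:kudla}(iii) it embeds in $Z[-c+1,1-d/2]\rtimes1$, which gives (b). Its first occurrence in the companion tower is at level $l$, so (a) follows from \eqref{eq:cons}. Finally, $\theta(\xi,W)$ has level $-b$ with $b=n+d-4-l\geq l+4$, and Proposition \ref{prop:non} applies.
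\end{proof}

\begin{thebibliography}{BMSZ}

\bibitem[AG]{AG} H.~Atobe and W.~T.~Gan, \emph{Local theta correspondence of tempered representations and Langlands parameters}, Invent. Math. \textbf{210} (2017).

\bibitem[AM]{AM} H.~Atobe and A.~M\'inguez, \emph{Unitary dual of $p$-adic split $\mathrm{SO}_{2n+1}$ and $\mathrm{Sp}_{2n}$: the good parity case (and slightly beyond)}, preprint, 2025.

\bibitem[Ba]{Ba} P.~Baki\'c, \emph{Theta lifts of generic representations for dual pairs $(\mathrm{Sp}_{2n},\mathrm{O}(V))$}, arXiv:1811.04293.

\bibitem[BH1]{BH1} P.~Baki\'c and M.~Hanzer, \emph{Theta correspondence for $p$-adic dual pairs of type I}, J. Reine Angew. Math. \textbf{774} (2021).

\bibitem[BH2]{BH2} P.~Baki\'c and M.~Hanzer, \emph{Theta correspondence and Arthur packets: on the Adams conjecture}, arXiv:2211.08596.

\bibitem[BMSZ]{BMSZ} D.~Barbasch, J.-J.~Ma, B.~Sun and C.-B.~Zhu, \emph{Special unipotent representations of real classical groups: construction and unitarity}, arXiv:1712.05552.

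\bibitem[BM]{BM} D.~Barbasch and A.~Moy, \emph{A unitarity criterion for $p$-adic groups}, Invent. Math. \textbf{98} (1989).

\bibitem[BZ]{BZ} J.~Bernstein and A.~Zelevinsky, \emph{Representations of the group $GL(n,F)$, where $F$ is a local non-Archimedean field}, Russian Math. Surveys \textbf{31} (1976).

\bibitem[BB]{BB} P.~Blanc and J.-L.~Brylinski, \emph{Cyclic homology and the Selberg principle}, J. Funct. Anal. \textbf{109} (1992).

\bibitem[BW]{BW} A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem[CZ1]{CZ1} R.~Chen and J.~Zou, \emph{Big theta equals small theta generically}, arXiv:2309.06343.

\bibitem[CZ2]{CZ2} R.~Chen and J.~Zou, \emph{Unitary dual of classical groups via theta lifting: good parity case}, arXiv:2612.43812.

\bibitem[CHH]{CHH} M.~Cowling, U.~Haagerup and R.~Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988).

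\bibitem[GI]{GI} W.~T.~Gan and A.~Ichino, \emph{Formal degrees and local theta correspondence}, Invent. Math. \textbf{195} (2014).

\bibitem[GT]{GT} W.~T.~Gan and S.~Takeda, \emph{A proof of the Howe duality conjecture}, J. Amer. Math. Soc. \textbf{29} (2016).

\bibitem[HLS]{HLS} M.~Harris, J.-S.~Li and B.~Sun, \emph{Theta correspondences for close unitary groups}, in: Arithmetic geometry and automorphic forms, Adv. Lect. Math. \textbf{19}, 2011.

\bibitem[Ha]{Ha} A.~Hazeltine, \emph{The Adams conjecture and intersections of local Arthur packets}, arXiv:2403.17867.

\bibitem[He]{He} H.~He, \emph{Unitary representations and theta correspondence for type I classical groups}, J. Funct. Anal. \textbf{199} (2003).

\bibitem[HN]{HN} N.~Higson and V.~Nistor, \emph{Cyclic homology of totally disconnected groups acting on buildings}, J. Funct. Anal. \textbf{141} (1996).

\bibitem[Ho]{Ho} R.~Howe, \emph{On a notion of rank for unitary representations of the classical groups}, in: Harmonic analysis and group representations, Liguori, Naples, 1982.

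\bibitem[Ku]{Ku} S.~Kudla, \emph{On the local theta-correspondence}, Invent. Math. \textbf{83} (1986).

\bibitem[KR]{KR} S.~Kudla and S.~Rallis, \emph{Ramified degenerate principal series representations for $\mathrm{Sp}(n)$}, Israel J. Math. \textbf{78} (1992).

\bibitem[Li1]{Li1} J.-S.~Li, \emph{Singular unitary representations of classical groups}, Invent. Math. \textbf{97} (1989).

\bibitem[Li2]{Li2} J.-S.~Li, \emph{On the classification of irreducible low rank unitary representations of classical groups}, Compositio Math. \textbf{71} (1989).

\bibitem[Mo]{Mo} C.~M{\oe}glin, \emph{Conjecture d'Adams pour la correspondance de Howe et filtration de Kudla}, in: Arithmetic geometry and automorphic forms, Adv. Lect. Math. \textbf{19}, 2011.

\bibitem[MVW]{MVW} C.~M{\oe}glin, M.-F.~Vign\'eras and J.-L.~Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. \textbf{1291}, Springer, 1987.

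\bibitem[Oh]{Oh} H.~Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. \textbf{113} (2002).

\bibitem[Se]{Se} M.~H.~\c{S}eng\"un, \emph{Theta correspondence as a $C^*$-correspondence}, arXiv:2607.04933.

\bibitem[SZ]{SZ} B.~Sun and C.-B.~Zhu, \emph{Conservation relations for local theta correspondence}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem[Ta]{Ta} M.~Tadi\'c, \emph{Geometry of dual spaces of reductive groups (non-archimedean case)}, J. Analyse Math. \textbf{51} (1988).

\bibitem[Vo]{Vo} D.~Vogan, \emph{Unitarizability of certain series of representations}, Ann. of Math. \textbf{120} (1984).

\bibitem[Wa]{Wa} J.-L.~Waldspurger, \emph{D\'emonstration d'une conjecture de dualit\'e de Howe dans le cas $p$-adique, $p\neq2$}, in: Festschrift in honor of I.~I.~Piatetski-Shapiro, Part I, 1990.

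\bibitem[Ya]{Ya} S.~Yamana, \emph{Degenerate principal series representations for quaternionic unitary groups}, Israel J. Math. \textbf{185} (2011).

\end{thebibliography}

\end{document}
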